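\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem*{SA*}{Standing Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\ol}{\overline}
\newcommand{\rc}{\operatorname{rc}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{$C^*$-algebras associated to arbitrary graphs of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define a $C^*$-algebra by generators and relations for every graph of groups, and identify it with the compact operators tensored with the crossed product of a boundary of the Bass--Serre tree by the fundamental group. This removes all three hypotheses (local finiteness, nonsingularity and countability) from a theorem of Brownlowe, Mundey, Pask, Spielberg and Thomas. In the countable case we characterise nuclearity, and prove that a simple graph of groups algebra is elementary, or a UCT Kirchberg algebra, or stably isomorphic to the crossed product of a subodometer. We then show that the third class is not classifiable. Every radius of comparison occurs in it, and $K_0$ can be perforated even when the fundamental group is finitely generated. In particular, there are minimal topologically free actions of amenable groups on the Cantor set whose crossed products are not $\ZZ$-stable.
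\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec: intro}

A group acting on a tree also acts on the boundary of that tree, and the resulting crossed product can often be presented by generators and relations of Cuntz--Krieger type. Early instances are due to Spielberg \cite{Sp} for free products, Robertson \cite{Rob} for free uniform tree lattices, and Okayasu \cite{O} for finite graphs of finite groups. Since Bass--Serre theory \cite{Se} describes every action on a tree without inversions by a graph of groups, one would like to read off such a presentation from the graph of groups in general.

Brownlowe, Mundey, Pask, Spielberg and Thomas \cite{BMPST} did this for a large class. They attach a universal algebra $C^*(\GG)$ to a graph of groups $\GG$ with underlying graph $\G$, and their main theorem \cite[Theorem~4.1]{BMPST} is an isomorphism
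\begin{equation}\label{eq: intro}
C^*(\GG)\cong\KK(\ell^2(\G^0))\otimes\big(C(\partial X)\rtimes\Lambda\big),
\end{equation}
where $\Lambda$ is the fundamental group and $X$ is the Bass--Serre tree. They assume that $X$ is locally finite and has no leaves, and that the groups are countable. The first assumption is the serious one. It excludes every free product of infinite groups, and more generally every splitting over a subgroup of infinite index in a vertex group.

Subsequent work on presentations has largely kept finiteness assumptions of this kind. This includes the Cuntz--Pimsner model of Mundey and Rennie \cite{MR}, the study of multitrees in \cite{BSTW}, and Wu's theory for directed graphs of groups \cite{Wu}. For trees that are not locally finite, Bryder, Ivanov and Omland \cite{BIO} and Ma, Wang and Yang \cite{MWY} study simplicity and pure infiniteness of the reduced crossed product. The closest precedent for \eqref{eq: intro} in that setting is the work of Hasegawa \cite{Has}, which covers amalgamated free products acting on the whole compactified tree.

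Our first result, Theorem~\ref{thm: main}, proves \eqref{eq: intro} for every graph of groups. As with infinite directed graphs \cite{FLR}, the summation relation is imposed only at vertices where it is a finite sum, and the other vertices become points of the boundary. We may also omit the relation at any further set of vertices, so the theorem includes Toeplitz versions of $C^*(\GG)$. The proof retains the matrix units used in \cite{BMPST}, but replaces cylinder sets by half-trees. The fundamental group permutes the half-trees, so no case analysis is needed.

We next ask what the simple algebras look like. For countable graphs of groups, Theorem~\ref{thm: nuclear} shows that a nonzero $C^*(\GG)$ is nuclear exactly when all vertex groups are amenable, and Theorem~\ref{thm: simple} shows that simplicity forces this. A simple $C^*(\GG)$ is then elementary, or a UCT Kirchberg algebra, or stably isomorphic to the crossed product of a subodometer of an amenable group. This extends the dichotomy of \cite[Section~7.2]{BMPST} for graphs of infinite cyclic groups. In that dichotomy the subodometers give Bunce--Deddens algebras, so both alternatives absorb the Jiang--Su algebra $\ZZ$ and are classified by $K$-theory and traces.

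It is natural to hope that every non-elementary simple $C^*(\GG)$ is classifiable in this sense. Theorem~\ref{thm: rays} shows that this is false, already for locally finite nonsingular graphs of groups. For each $r\in(0,\infty]$ we construct a ray of groups whose boundary crossed product is simple and nuclear, with radius of comparison $r$ and perforated $K_0$-group. A second construction produces perforation with a fundamental group on three generators.

These examples bear on a problem that does not mention trees. Let a countable group act minimally, topologically freely and amenably on the Cantor set. If the group is nonamenable, the crossed product is a Kirchberg algebra; see Liu, Ma and Wu \cite{LMW}, and Elek and Tim\'ar \cite{ET} for free actions. If the group is amenable and the action is free, the crossed product is $\ZZ$-stable by work of Glasner and Liu \cite{GL}. Joseph \cite{J} found minimal topologically free actions of amenable groups that are not essentially free, and recorded the conjecture that mean dimension zero should still give $\ZZ$-stability for topologically free actions. Gardella, Geffen, Gesing, Kopsacheilis and Naryshkin \cite{GGGKN} proved that Joseph's examples are $\ZZ$-stable and posed the general problem. Theorem~\ref{thm: rays} disproves the conjecture in the topologically free form, even for equicontinuous Cantor actions of finitely generated elementary amenable groups. The earlier examples known to us without $\ZZ$-stability use infinite-dimensional spaces \cite{GK}, or nonamenable groups and nonnuclear crossed products (see for instance \cite{BP}).

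Two ideas in the constructions are borrowed. Obstructing positivity in $K_0$ with Chern classes is due to Villadsen \cite{V}, and was refined by Toms \cite{To} to realise every radius of comparison. Obtaining topological freeness from finite actions in which a given subgroup moves few points is the mechanism behind Joseph's examples. What we add is a way to make the stabilisers supply Villadsen's independent coordinates while the group stays amenable. We do not determine which Kirchberg algebras are graph of groups algebras, and we do not characterise the $\ZZ$-stable subodometers.

\section{Background}\label{sec: background}

We fix notation for graphs of groups in Section~\ref{subsec: BS}, describe the boundary of a general tree in Section~\ref{subsec: boundary}, and state the results we need about $C^*$-algebras in Section~\ref{subsec: cstar}. Our conventions follow \cite{BMPST}, except that nothing is assumed countable unless we say so.

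\subsection{Bass--Serre theory}\label{subsec: BS}

A \emph{graph} $\G$ has a vertex set $\G^0$, an edge set $\G^1$, maps $r,s:\G^1\to\G^0$, and a fixed-point-free involution $e\mapsto\ol e$ of $\G^1$ with $s(e)=r(\ol e)$. A \emph{path} $e_1e_2\dots$ satisfies $s(e_i)=r(e_{i+1})$ and has range $r(e_1)$. It is \emph{reduced} if $e_{i+1}\ne\ol{e_i}$ for all $i$. The \emph{valence} of a vertex $x$ is $|r^{-1}(x)|$.

A \emph{graph of groups} $\GG$ consists of a nonempty connected graph $\G$, groups $G_x$ for $x\in\G^0$ and $G_e=G_{\ol e}$ for $e\in\G^1$, and monomorphisms $\alpha_e:G_e\to G_{r(e)}$. Choose transversals $\Sigma_e\ni1$ for $G_{r(e)}/\alpha_e(G_e)$, and put
\[
x\GG^1=\{hf: r(f)=x,\ h\in\Sigma_f\}.
\]
We call $x$ \emph{regular} if $x\GG^1$ is finite and nonempty.

Fix a vertex $v$ and a maximal subtree $T$ of $\G$. The \emph{fundamental group} $\Lambda=\pi_1(\GG,T)$ is generated by the groups $G_x$ and elements $\lambda_e$, $e\in\G^1$, subject to
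\begin{equation}\label{eq: presentation}
\lambda_{\ol e}=\lambda_e^{-1},\qquad \alpha_e(g)\lambda_e=\lambda_e\alpha_{\ol e}(g)\quad(g\in G_e),\qquad \lambda_e=1\quad(e\in T^1).
\end{equation}
Each $G_x$ embeds in $\Lambda$. The \emph{Bass--Serre tree} $X$ has vertices $[\gamma,x]=(\gamma G_x,x)$ and edges $[\gamma,e]=(\gamma\alpha_e(G_e),e)$ for $\gamma\in\Lambda$, with
\[
r([\gamma,e])=[\gamma,r(e)]\quad\text{and}\quad\ol{[\gamma,e]}=[\gamma\lambda_e,\ol e].
\]
It is a tree \cite[I.5.3]{Se}, and $\Lambda$ acts on it without inversions by left multiplication. The edges with range $[\gamma,x]$ are the $[\gamma h,f]$ with $hf\in x\GG^1$, each listed once. One calls $\GG$ \emph{locally finite} if $X$ is, and \emph{nonsingular} if $X$ has no vertex of valence one.

\subsection{Boundaries of trees}\label{subsec: boundary}

Let $X$ be any tree. An \emph{end} is a class of infinite reduced paths, two paths being equivalent if they have a common tail. Let $\ol X$ be the set of all vertices and ends. For $w\in X^0$ and $\xi\in\ol X$ there is a unique reduced path with range $w$ that leads to $\xi$, and we call it the \emph{geodesic} from $w$ to $\xi$. For $a\in X^1$, the \emph{half-tree} $Z(a)$ is the set of $\xi\in\ol X$ such that the geodesic from $r(a)$ to $\xi$ starts with $a$. Thus
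\begin{equation}\label{eq: half trees}
\ol X=Z(a)\sqcup Z(\ol a)\quad\text{and}\quad\ol X\setminus\{w\}=\bigsqcup_{r(a)=w}Z(a).
\end{equation}
The half-trees generate a topology on $\ol X$, which is the one used in \cite[Section~5.2]{BO}. The next lemma takes the place of the presentation by cylinder sets in \cite[Section~4]{BMPST}.

\begin{lem}\label{lem: universal}
Let $N$ be a set of vertices of $X$, each of finite valence. Then $\ol X\setminus N$ is compact and Hausdorff. The map $p_a\mapsto\chi_{Z(a)}$ identifies $C(\ol X\setminus N)$ with the universal unital $C^*$-algebra generated by projections $p_a$, $a\in X^1$, such that
\begin{itemize}
\item[(H1)] $p_a+p_{\ol a}=1$;
\item[(H2)] $p_ap_b=0$ if $a\ne b$ and $r(a)=r(b)$; and
\item[(H3)] $\sum_{r(a)=w}p_a=1$ for $w\in N$.
\end{itemize}
\end{lem}

\begin{proof}
If $ab$ is a reduced path, then $p_b\le1-p_{\ol a}=p_a$. So projections decrease along reduced paths. After reversing them if necessary, any two edges are the first and last edges of a reduced path. By (H1) the generators therefore commute, and it remains to find the characters.

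A character is given by the set $O$ of edges $a$ on which $p_a$ takes the value $1$. Relations (H1) and (H2) say that $O$ contains exactly one of $a$ and $\ol a$ for each $a$, and at most one edge with any given range. By \eqref{eq: half trees}, each set $O_\xi=\{a:\xi\in Z(a)\}$ has these properties, and distinct points give distinct sets.

Conversely, let $O$ have these properties. Start at any vertex, and keep following the edge of $O$ whose range is the current vertex. This traces a reduced path, which either stops at a vertex $\xi$ or defines an end $\xi$. Let $a\in O_\xi$. We claim that the geodesic from $r(a)$ to $\xi$ contains an edge of $O$. If $\xi$ is an end, the geodesic shares a tail with the path just traced. If $\xi$ is a vertex and $b$ is the last edge of the geodesic, then $\ol b\notin O$ because $r(\ol b)=\xi$, and so $b\in O$. This proves the claim. Since projections decrease along the geodesic, $a\in O$. Hence $O_\xi\subseteq O$, and (H1) gives equality.

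Finally, $O_\xi$ satisfies (H3) at $w$ exactly when $\xi\ne w$. So the spectrum is $\ol X\setminus N$, with the topology generated by the half-trees.
\end{proof}

\begin{dfn}\label{def: boundary}
Let $X$ be the Bass--Serre tree of $\GG$, and let $R$ be a set of regular vertices of $\G$. We put
\[
\partial_RX=\ol X\setminus\{[\gamma,x]:\gamma\in\Lambda,\ x\in R\}.
\]
When $R$ contains every regular vertex we write $\partial X$, and call this compact $\Lambda$-space the \emph{boundary} of $X$.
\end{dfn}

If $X$ has an edge, then $\partial X$ consists of the ends and the vertices of infinite valence, and it is empty only when $X$ is finite. If in addition $\GG$ is nonsingular, then $\partial X$ is the closure of the set of ends, as in \cite{BIO,MWY}. If $\GG$ is also locally finite, it is the boundary used in \cite{BMPST}.

\subsection{$C^*$-algebra background}\label{subsec: cstar}

Let a countable group $\Lambda$ act on a nonempty compact metrisable space $\Omega$. We write $C(\Omega)\rtimes\Lambda$ for the full crossed product, and identify $C(\Omega)$ and $\Lambda$ with their images in it. The action is \emph{topologically free} if the fixed set of each $\gamma\ne1$ has empty interior. We use the following facts.
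\begin{itemize}
\item[(F1)] The action is amenable if and only if $C(\Omega)\rtimes_r\Lambda$ is nuclear. In that case the full and reduced crossed products agree \cite[Theorems~4.3.4 and~4.4.3]{BO} and satisfy the UCT \cite{Tu}.
\item[(F2)] The full crossed product is simple if and only if the action is minimal and topologically free and the full and reduced crossed products agree \cite{AS}.
\item[(F3)] Suppose the action is minimal and topologically free, and every nonempty open set contains a clopen set $U$ with $\gamma U\subsetneq U$ for some $\gamma$. Then $C(\Omega)\rtimes_r\Lambda$ is purely infinite \cite{A,LS}.
\end{itemize}

Now let $A$ be unital, nuclear and stably finite. Its \emph{radius of comparison} $\rc(A)$ is the infimum of the numbers $r>0$ with the following property: if $a,b$ are positive matrices over $A$ and $d_\tau(a)+r<d_\tau(b)$ for all tracial states $\tau$, then $a$ is Cuntz subequivalent to $b$. Here $d_\tau(a)=\lim_n\tau(a^{1/n})$. (Quasitraces on $A$ are traces \cite{Haa}.) In particular, if $p,q$ are projections with $\tau(q)-\tau(p)\ge\delta$ for all $\tau$, and $[q]-[p]\notin K_0(A)^+$, then $\rc(A)\ge\delta$. We call $K_0(A)$ \emph{perforated} if it has an element outside $K_0(A)^+$ with a positive integer multiple in $K_0(A)^+\setminus\{0\}$.
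\begin{itemize}
\item[(F4)] If $A$ has a recursive subhomogeneous decomposition with compact metrisable base spaces $D_i$ and matrix sizes $n_i$, then $\rc(A)\le\max_i\dim D_i/(2n_i)$ \cite[Theorems~4.6 and~5.1]{To}.
\item[(F5)] If $A=\varinjlim A_k$ with unital maps, and all quotients of $A$ and of the $A_k$ are stably finite, then $\rc(A)\le\liminf_k\rc(A_k)$ \cite[Propositions~3.2.3 and~3.2.4]{BRTTW}.
\item[(F6)] If $A$ is simple and $K_0(A)$ is perforated, then $A$ is not $\ZZ$-stable \cite{GJS}. For separable algebras, $\ZZ$-stability passes to hereditary subalgebras \cite{TW}.
\end{itemize}

\section{The $C^*$-algebra of an arbitrary graph of groups}\label{sec: algebra}

In this section we give the generators and relations, compare them with those of \cite{BMPST}, and derive the identities needed for the main theorem. Throughout, $\GG$ is any graph of groups and $R$ is a set of regular vertices.

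\begin{dfn}\label{def: family}
A \emph{$(\GG,R)$-family} consists of partial isometries $S_e$, $e\in\G^1$, and representations $g\mapsto U_{x,g}$ of the groups $G_x$ by partial unitaries. Writing $P_x=U_{x,1}$, $Q_e=S_eS_e^*$ and $Q_{hf}=U_{r(f),h}Q_fU_{r(f),h}^*$, we require that
\begin{itemize}
\item[(G1)] $P_xP_y=0$ for $x\ne y$;
\item[(G2)] $U_{r(e),\alpha_e(g)}S_e=S_eU_{s(e),\alpha_{\ol e}(g)}$ for $e\in\G^1$ and $g\in G_e$;
\item[(G3)] $P_{s(e)}=S_e^*S_e+Q_{\ol e}$ for $e\in\G^1$;
\item[(G4a)] for each $x\in\G^0$, the projections $Q_{hf}$, $hf\in x\GG^1$, are mutually orthogonal; and
\item[(G4b)] $P_x=\sum_{hf\in x\GG^1}Q_{hf}$ for $x\in R$.
\end{itemize}
We write $C^*(\GG,R)$ for the $C^*$-algebra generated by a universal $(\GG,R)$-family $\{u_{x,g},s_e\}$. When $R$ contains every regular vertex we write $C^*(\GG)$.
\end{dfn}

The universal algebra exists because all generators have norm at most one.

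\begin{rmk}\label{rmk: agree}
Relations (G1)--(G3) are those of \cite[Definition~3.1]{BMPST}. The fourth relation there expresses $S_e^*S_e$ as the sum of the $Q_{hf}$ over $hf\in s(e)\GG^1\setminus\{1\ol e\}$. Given (G3), this is (G4b) at $s(e)$. It implies (G4a) at $s(e)$, since projections whose sum is a projection are orthogonal. So for the graphs of groups treated in \cite{BMPST}, provided $\G$ has an edge, our $C^*(\GG)$ is the same as theirs.
\end{rmk}

\begin{lem}\label{lem: identities}
In a $(\GG,R)$-family put $T_e=S_e+S_{\ol e}^*$. Then for $e\in\G^1$ and $g\in G_e$:
\begin{enumerate}
\item $T_e^*=T_{\ol e}$, $T_e^*T_e=P_{s(e)}$ and $T_eT_e^*=P_{r(e)}$;
\item $U_{r(e),\alpha_e(g)}T_e=T_eU_{s(e),\alpha_{\ol e}(g)}$;
\item $Q_eT_e=S_e$ and $T_eQ_{\ol e}T_e^*=P_{r(e)}-Q_e$; and
\item $U_{r(e),\alpha_e(g)}Q_eU_{r(e),\alpha_e(g)}^*=Q_e$.
\end{enumerate}
\end{lem}

\begin{proof}
By (G3), $S_e^*S_e$ and $Q_{\ol e}$ are orthogonal subprojections of $P_{s(e)}$. Applying this to $e$ and to $\ol e$ gives $S_eS_{\ol e}=0=S_{\ol e}S_e$ and $S_e=P_{r(e)}S_eP_{s(e)}$. Hence $T_e^*T_e=S_e^*S_e+Q_{\ol e}=P_{s(e)}$, and (1) follows. For (2), add (G2) for $(e,g)$ to the adjoint of (G2) for $(\ol e,g^{-1})$. For (3), we have $Q_eT_e=S_e+S_e(S_{\ol e}S_e)^*=S_e$. Therefore $T_eQ_{\ol e}=(Q_{\ol e}T_{\ol e})^*=S_{\ol e}^*$, and $T_eQ_{\ol e}T_e^*=S_{\ol e}^*S_{\ol e}=P_{r(e)}-Q_e$. By (G2), the left side of (4) is $S_eP_{s(e)}S_e^*=Q_e$.
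\end{proof}

Part (4) shows that the relations do not depend on the transversals.

\section{The $C^*$-algebraic Bass--Serre theorem in general}\label{sec: main}

We now prove \eqref{eq: intro} with no hypothesis on $\GG$. Write $\theta_{x,y}$ for the standard matrix units of $\KK(\ell^2(\G^0))$, and $\chi_a\in C(\partial_RX)$ for the restriction of $\chi_{Z(a)}$.

\begin{thm}\label{thm: main}
Let $\GG$ be any graph of groups, and let $R$ be any set of regular vertices. There is an isomorphism
\[
\Phi:C^*(\GG,R)\to\KK(\ell^2(\G^0))\otimes\big(C(\partial_RX)\rtimes\Lambda\big)
\]
such that $\Phi(u_{x,g})=\theta_{x,x}\otimes g$ and $\Phi(s_e)=\theta_{r(e),s(e)}\otimes\chi_{[1,e]}\lambda_e$. In particular, \eqref{eq: intro} holds for every graph of groups.
\end{thm}

We construct $\Phi$ in Proposition~\ref{prop: Phi}, and a left inverse in Proposition~\ref{prop: Psi}. Put $A=C(\partial_RX)\rtimes\Lambda$. In this section $P_x$, $Q_e$ and $T_e$ refer to the universal family.

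\begin{ntn}
For $x\in\G^0$, let $e_1\dots e_n$ be the reduced path in $T$ with range $v$ and source $x$. Put $m_x=T_{e_1}\cdots T_{e_n}$, with $m_v=P_v$. By Lemma~\ref{lem: identities}(1) and (G1),
\begin{equation}\label{eq: m}
m_x^*m_x=P_x\quad\text{and}\quad m_xm_y^*=\delta_{x,y}P_v.
\end{equation}
\end{ntn}

\begin{prop}\label{prop: Phi}
The formulas in Theorem~\ref{thm: main} define a surjective homomorphism $\Phi$.
\end{prop}

\begin{proof}
We check that the proposed images form a $(\GG,R)$-family. Relation (G1) is clear. Since $\alpha_e(g)$ fixes the edge $[1,e]$, it commutes with $\chi_{[1,e]}$, so (G2) follows from \eqref{eq: presentation}. The image of $s_e$ has final projection $\theta_{r(e),r(e)}\otimes\chi_{[1,e]}$. Its initial projection is
\[
\theta_{s(e),s(e)}\otimes\chi_{[\lambda_{\ol e},e]}=\theta_{s(e),s(e)}\otimes(1-\chi_{[1,\ol e]}),
\]
because $[\lambda_{\ol e},e]$ is the reversal of $[1,\ol e]$. This gives (G3). The image of $Q_{hf}$ is $\theta_{x,x}\otimes\chi_{[h,f]}$, where $x=r(f)$. The $[h,f]$ are the edges with range $[1,x]$, so (G4a) and (G4b) follow from \eqref{eq: half trees}. Thus $\Phi$ exists.

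Next,
\[
\Phi(T_e)=\theta_{r(e),s(e)}\otimes\big(\chi_{[1,e]}+\chi_{[\lambda_e,\ol e]}\big)\lambda_e=\theta_{r(e),s(e)}\otimes\lambda_e,
\]
and so $\Phi(m_x)=\theta_{v,x}\otimes1$. The image of $\Phi$ therefore contains $\theta_{x,y}\otimes b$ for all $x,y$, whenever $b$ is an element of a vertex group, some $\lambda_e$, or some $\chi_{[1,e]}$. These elements $b$ generate $A$, by Lemma~\ref{lem: universal}.
\end{proof}

\begin{prop}\label{prop: Psi}
There is a unital homomorphism $\psi:A\to P_vC^*(\GG,R)P_v$ such that, for $g\in G_x$ and $e\in\G^1$,
\[
\psi(g)=m_xu_{x,g}m_x^*,\qquad\psi(\lambda_e)=m_{r(e)}T_em_{s(e)}^*,\qquad\psi(\chi_{[1,e]})=m_{r(e)}Q_em_{r(e)}^*.
\]
\end{prop}

\begin{proof}
By \eqref{eq: m} and Lemma~\ref{lem: identities}(1) and (2), the first two formulas give unitaries in the corner that satisfy the relations of the vertex groups and the first two relations in \eqref{eq: presentation}. If $e\in T^1$, then either $m_{s(e)}=m_{r(e)}T_e$ or $m_{r(e)}=m_{s(e)}T_{\ol e}$. In both cases $m_{r(e)}T_em_{s(e)}^*=P_v$. So we have a unitary representation $\nu$ of $\Lambda$ in the corner.

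Define projections
\[
p_{[\gamma,e]}=\nu(\gamma)\,m_{r(e)}Q_em_{r(e)}^*\,\nu(\gamma)^*.
\]
They are well defined by Lemma~\ref{lem: identities}(4), and $\nu(\gamma)p_a\nu(\gamma)^*=p_{\gamma a}$ for every edge $a$ of $X$. By Lemma~\ref{lem: identities}(3),
\[
p_{[\gamma\lambda_e,\ol e]}=\nu(\gamma)\,m_{r(e)}T_eQ_{\ol e}T_e^*m_{r(e)}^*\,\nu(\gamma)^*=P_v-p_{[\gamma,e]},
\]
which is (H1). For $hf\in x\GG^1$ we have $p_{[\gamma h,f]}=\nu(\gamma)m_xQ_{hf}m_x^*\nu(\gamma)^*$. So (G4a) gives (H2), and (G4b) gives (H3) at the vertices over $R$. Lemma~\ref{lem: universal} now provides a unital representation of $C(\partial_RX)$ with $\chi_a\mapsto p_a$. It is covariant for $\nu$, and we let $\psi$ be the integrated form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
By \eqref{eq: m}, the formula $\Psi(\theta_{x,y}\otimes b)=m_x^*\psi(b)m_y$ defines compatible homomorphisms on the matrix algebras over $A$ indexed by finite subsets of $\G^0$. Hence it defines a homomorphism on $\KK(\ell^2(\G^0))\otimes A$. We have $\Psi\Phi(u_{x,g})=u_{x,g}$ and $\Psi\Phi(s_e)=Q_eT_e=s_e$. So the surjection $\Phi$ is injective.
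\end{proof}

\section{On nuclearity and simplicity}\label{sec: structure}

We use Theorem~\ref{thm: main} to characterise nuclearity in Section~\ref{subsec: nuclear}, and to describe the simple algebras in Section~\ref{subsec: simple}.

\begin{SA*}
From now on $\G$ and all vertex groups are countable, and $\partial X\ne\emptyset$.
\end{SA*}

\subsection{Nuclearity}\label{subsec: nuclear}

The implications from (1) in the next theorem were observed in \cite[Section~5.4]{BMPST}; the point is that they reverse.

\begin{thm}\label{thm: nuclear}
The following are equivalent:
\begin{enumerate}
\item every vertex group is amenable;
\item the action of $\Lambda$ on $\partial X$ is amenable;
\item $C^*(\GG)$ is nuclear;
\item the quotient map $C(\partial X)\rtimes\Lambda\to C(\partial X)\rtimes_r\Lambda$ is injective.
\end{enumerate}
When they hold, $C^*(\GG)$ satisfies the UCT.
\end{thm}

We need a lemma about vertex stabilisers.

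\begin{lem}\label{lem: stabiliser}
Let $H$ be the stabiliser of a vertex $w$ of $X$. Then $H$ has a finite orbit in $\partial X$, or $\partial X$ is an inverse limit of finite $H$-sets with surjective connecting maps. In either case $H$ preserves a probability measure on $\partial X$.
\end{lem}

\begin{proof}
Suppose that $\partial X$ contains a vertex, and let $n$ be the least distance from $w$ to such a vertex. All vertices at distance less than $n$ have finite valence, so the sphere of radius $n$ about $w$ is finite. Its intersection with $\partial X$ is a nonempty finite $H$-invariant set, and we take normalised counting measure on it.

Otherwise $X$ is locally finite and $\partial X$ is its space of ends. Then $\partial X=\varprojlim E_n$, where $E_n$ is the finite set of vertices at distance $n$ from $w$ that lie on a geodesic from $w$ to an end. Give $w$ mass one, and divide the mass of each point of $E_n$ equally among its preimages in $E_{n+1}$. The resulting measure is $H$-invariant.
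\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: nuclear}]
If (1) holds, the action on $\ol X$ is amenable by \cite[Proposition~5.2.1 and Lemma~5.2.6]{BO}, which do not require local finiteness. Restricting to $\partial X$ gives (2). By Theorem~\ref{thm: main} and (F1), and since nuclearity passes to corners and quotients, (2) and (3) are equivalent and imply (4) and the UCT.

Assume (4). Let $H=G_x$, which is the stabiliser of $[1,x]$, and let $\mu$ be an $H$-invariant probability measure on $\partial X$. The measure $\sum_{\gamma H}\delta_{\gamma H}\times\gamma_*\mu$ on $(\Lambda/H)\times\partial X$ is $\Lambda$-invariant. Translations and multiplication operators on its $L^2$-space give a representation of the full crossed product, in which the characteristic function of $\{H\}\times\partial X$ is an $H$-fixed unit vector. By (4), the associated state is defined on the reduced crossed product. It restricts to a state on $C_r^*(H)$ that equals $1$ on $H$. Hence $H$ is amenable.
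\end{proof}

\subsection{Simplicity}\label{subsec: simple}

A \emph{subodometer} is the action of a group $G_0$ on $\varprojlim G_0/G_n$, where $G_0\supseteq G_1\supseteq\cdots$ are subgroups of finite index. Equivalently, it is an inverse limit of transitive actions on finite sets.

\begin{thm}\label{thm: simple}
The algebra $C^*(\GG)$ is simple if and only if all vertex groups are amenable and the action on $\partial X$ is minimal and topologically free. In that case exactly one of the following holds:
\begin{enumerate}
\item $\partial X$ is finite, and $C^*(\GG)$ is the algebra of compact operators on a Hilbert space;
\item $\partial X$ is infinite, $\Lambda$ fixes no vertex of $X$, and $C^*(\GG)$ is a UCT Kirchberg algebra;
\item $\partial X$ is infinite, $\Lambda$ fixes a vertex of $X$ and is amenable, the action on $\partial X$ is a subodometer, and $C^*(\GG)$ is stably finite.
\end{enumerate}
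\end{thm}

The contraction argument used for (2) is standard; compare \cite{LS,BIO,MWY}.

\begin{proof}
The first assertion follows from (F2) and Theorems~\ref{thm: main} and~\ref{thm: nuclear}. Suppose that $C^*(\GG)$ is simple. If $\partial X$ is finite, the action is free and transitive. The crossed product is then a matrix algebra, and (1) holds. Assume now that $\partial X$ is infinite. By minimality it has no finite orbits and no isolated points.

Suppose that $\Lambda$ fixes a vertex. Then $\Lambda$ is a vertex group, and so is amenable. By Lemma~\ref{lem: stabiliser}, $\partial X$ is an inverse limit of finite $\Lambda$-sets, and minimality makes each of them transitive. The invariant measure gives a tracial state on the crossed product, which is faithful by simplicity. So (3) holds.

Suppose that $\Lambda$ fixes no vertex. If every element fixed a vertex, then so would every finitely generated subgroup \cite[I.6.5]{Se}. By compactness $\Lambda$ would fix a point of $\ol X$. This point would be an end, contradicting the absence of finite orbits. So some $\gamma\in\Lambda$ fixes no vertex, and therefore translates an axis \cite[I.6.4]{Se}. That is, there are an infinite reduced path $a_1a_2\dots$ and $n\ge1$ with $\gamma a_i=a_{i+n}$ for all $i$. Let $\xi$ be the end of this path. The clopen sets $U_i=Z(a_i)\cap\partial X$ decrease to $\{\xi\}$, and $\gamma U_i=U_{i+n}$. If $\gamma U_i=U_i$, then $U_i=\{\xi\}$ is open, which is impossible. Hence $\gamma U_i\subsetneq U_i$. By minimality and compactness, every nonempty open set contains a translate of some $U_i$. So (F3) applies, and with Theorem~\ref{thm: nuclear} we obtain (2).
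\end{proof}

\section{Rays of groups}\label{sec: rays}

In this section we show that the algebras in Theorem~\ref{thm: simple}(3) need not be $\ZZ$-stable. Section~\ref{subsec: obstruction} isolates the obstruction, and Sections~\ref{subsec: rc} and~\ref{subsec: fg} give the two constructions.

A chain $\Lambda=G_0\supsetneq G_1\supsetneq\cdots$ of finite-index subgroups defines a \emph{ray of groups}. Its graph is a ray $e_1e_2\dots$, with $G_{r(e_i)}=G_{i-1}$ and $G_{e_i}=G_{s(e_i)}=G_i$, and its monomorphisms are the inclusions. It is locally finite and nonsingular, its fundamental group is $\Lambda$, and its boundary is $\varprojlim\Lambda/G_i$ \cite[Section~5.3]{BMPST}. So every infinite subodometer is the boundary action of a ray of groups. Such an action is minimal, and its space is a Cantor set.

\begin{thm}\label{thm: rays}
There are rays of countable amenable groups $\GG$ for which the action on $\partial X$ is topologically free, the algebra $A=C(\partial X)\rtimes\Lambda$ is simple and nuclear, and $K_0(A)$ is perforated. In particular, neither $A$ nor $C^*(\GG)$ is $\ZZ$-stable. We can arrange either of the following:
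\begin{enumerate}
\item $\rc(A)$ is any prescribed $r\in(0,\infty]$, the group $\Lambda$ is locally virtually abelian, and $X$ is the rooted binary tree; or
\item $\Lambda$ is generated by three elements, and is an extension of $\Z$ by a locally virtually abelian normal subgroup.
\end{enumerate}
\end{thm}

The remaining value $\rc(A)=0$ is attained by the Bunce--Deddens algebras. By (F1), (F2) and (F6), in each construction it suffices to produce a topologically free subodometer of a group of the stated kind, to exhibit perforation, and for (1) to compute $\rc(A)$.

\subsection{An obstruction to positivity}\label{subsec: obstruction}

If $\Lambda$ acts on a set $E$ and $L$ is an abelian group, a \emph{cocycle} is a map $c:\Lambda\times E\to L$ with $c(gh,y)=c(g,hy)+c(h,y)$.

\begin{ntn}\label{ntn: bott}
Fix a rank-one projection over $C(\T^2)$ whose first Chern class generates $H^2(\T^2;\Z)$. For $L=\Z^{2n}$ we have $C^*(L)=C((\T^2)^n)$, and we let $b_L$ be the direct sum of the pullbacks of this projection to the $n$ factors. It has rank $n$. A complex vector bundle of rank $k\ge n$ over a $2n$-dimensional complex has a trivial subbundle of rank $k-n$. Hence
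\begin{equation}\label{eq: stable range}
N[b_L]\ge(N-1)n[1]\quad\text{in }K_0(C^*(L))\text{, for all }N\ge1.
\end{equation}
\end{ntn}

The next lemma is Villadsen's argument \cite{V}, applied in a family of representations of a crossed product.

\begin{lem}\label{lem: chern}
Let $\Lambda$ act on a finite set $E$, and let $L\cong\Z^{2n}$ be a subgroup of $\Lambda$. Let $\emptyset\ne W\subseteq U\subseteq E$, where $U$ is $L$-invariant and $L$ fixes $W$ pointwise. Suppose that for each $w\in W$ there is a cocycle $c_w:\Lambda\times E\to L$ such that
\begin{equation}\label{eq: independent}
c_w(a,y)=\delta_{y,w}\,a\qquad(a\in L,\ y\in U).
\end{equation}
If $p$ is a projection over $C(E)$ with $[\chi_Ub_L]-[p]\in K_0(C(E)\rtimes\Lambda)^+$, then
\[
\sum_{y\in E}\rank p(y)\le n(|U|-|W|).
\]
\end{lem}

\begin{proof}
For $\zeta=(\zeta_w)\in\widehat L^W$, represent $C(E)$ on $\ell^2(E)$ by multiplication operators, and represent $\Lambda$ by
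\[
g\cdot\delta_y=\prod_{w\in W}\zeta_w(c_w(g,y))\,\delta_{gy}.
\]
These covariant pairs depend continuously on $\zeta$, so they define a homomorphism
\[
\sigma:C(E)\rtimes\Lambda\to C\big(\widehat L^W,M_{|E|}(\C)\big).
\]
By \eqref{eq: independent}, $L$ acts on $\delta_w$ by the character $\zeta_w$, and its action on $\ell^2(U\setminus W)$ does not depend on $\zeta$. So $\sigma(\chi_Ub_L)$ has rank $n|U|$, and is the direct sum of a constant projection and the pullbacks of $b_L$ along the $|W|$ coordinate maps. Its total Chern class is $\prod_{i=1}^{n|W|}(1+z_i)$, where $z_i$ generates the second cohomology of the $i$th factor of $\widehat L^W=(\T^2)^{n|W|}$. In particular, its Chern class in degree $2n|W|$ is nonzero.

The projection $\sigma(p)$ is constant, of rank $j=\sum_y\rank p(y)$. If $[\chi_Ub_L]=[p]+[p']$ for a projection $p'$, then $\sigma(p')$ has rank $n|U|-j$ and has the same Chern classes as $\sigma(\chi_Ub_L)$. Therefore $n|U|-j\ge n|W|$.
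\end{proof}

\subsection{Prescribing the radius of comparison}\label{subsec: rc}

Write $r=d\omega$, where $d\in\{1,2,\dots,\infty\}$ and $0<\omega<1$. Let $V$ be the free abelian group of rank $2d$ (of countably infinite rank if $d=\infty$). We construct inductively finite $2$-groups $\Delta_k$, finite transitive $\Delta_k$-sets $E_k$ and $I_k$, and embeddings between the groups
\[
\Lambda_k=V^{I_k}\rtimes\Delta_k.
\]
We let $\Lambda_k$ act on $E_k$ through $\Delta_k$, and put
\[
\omega_k=|\Delta_k\backslash(E_k\times I_k)|\,/\,|E_k|.
\]
To start, $\Delta_0$ is trivial and $E_0$ and $I_0$ are points, so that $\omega_0=1$.

Suppose that $\Lambda_0\subseteq\dots\subseteq\Lambda_k$ have been constructed, with $\omega_k>\omega$, and that the nontrivial elements of each have been enumerated. The infinite group $\Lambda_k$ is residually a finite $2$-group. So there is a surjection $\pi_k:\Lambda_k\to F_k$ onto a finite $2$-group with $|F_k|>1/\omega$ that kills none of the first $k$ elements in any of these enumerations.

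Choose a power $N_k$ of $2$ and an integer $0<h_k<N_k$, and put $\epsilon_k=h_k/N_k$. The wreath product $B_k=F_k\wr\Z/N_k$ acts transitively on $Y_k=F_k\times\Z/N_k$. Embed $F_k$ in $B_k$ so that it acts by left multiplication on $h_k$ of the $N_k$ columns, and trivially on the others. Let $J_k=B_k/F_k$, with base point $j_k$. Define
\[
\Delta_{k+1}=\Delta_k\times B_k,\qquad E_{k+1}=E_k\times Y_k,\qquad I_{k+1}=I_k\times J_k.
\]
The $B_k$-orbits on $Y_k\times J_k$ correspond to the $F_k$-orbits on $Y_k$, so
\begin{equation}\label{eq: omega}
\omega_{k+1}=\omega_k\big(1-\epsilon_k(1-|F_k|^{-1})\big).
\end{equation}
Since the dyadic rationals are dense and $|F_k|^{-1}<\omega<\omega/\omega_k<1$, we can choose $\epsilon_k$ so that $\omega<\omega_{k+1}<\omega+2^{-k}$. Finally, embed $\Lambda_k$ in $\Lambda_{k+1}$ by
\begin{equation}\label{eq: embedding}
g=(a,\delta)\longmapsto\big(a\otimes j_k,\ (\delta,\pi_k(g))\big).
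\end{equation}
Here $a\otimes j_k$ is the function equal to $a(i)$ at $(i,j_k)$, and zero off $I_k\times\{j_k\}$. This map is a homomorphism because $F_k$ fixes $j_k$, and it is clearly injective.

Let $\Lambda=\bigcup_k\Lambda_k$, a countable locally virtually abelian group. The maps $\Lambda_m\to\Delta_m\to\Delta_k$, for $m\ge k$, are compatible with \eqref{eq: embedding}. So $\Lambda$ surjects onto each $\Delta_k$, and acts coordinatewise on $\Omega=\prod_kY_k=\varprojlim E_k$.

\begin{lem}\label{lem: first action}
The action of $\Lambda$ on $\Omega$ is topologically free. It is the boundary action of a ray of groups whose Bass--Serre tree is the rooted binary tree.
\end{lem}

\begin{proof}
Let $g\ne1$. For all large $k$, the element $g$ acts on $Y_k$ as $\pi_k(g)\ne1$, and so moves a point of $Y_k$. Hence it moves a point of every cylinder set. The action on each $E_k$ is transitive and factors through a finite $2$-group. So the chain of stabilisers of a point of $\Omega$ can be refined to a chain with all indices equal to $2$.
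\end{proof}

Put $A=C(\Omega)\rtimes\Lambda$. This is the inductive limit of the algebras $A_k=C(E_k)\rtimes\Lambda_k$. We bound its radius of comparison from both sides.

\begin{prop}\label{prop: lower}
The group $K_0(A)$ is perforated, and $\rc(A)\ge d\omega$.
\end{prop}

\begin{proof}
Since $\omega_k\to\omega>0$ and $|F_k|\ge2$, equation \eqref{eq: omega} gives $\sum_k\epsilon_k<\infty$. Thus $\kappa_k=\prod_{l\ge k}(1-\epsilon_l)$ tends to $1$.

Fix a positive integer $d'\le d$, a direct summand $V'\cong\Z^{2d'}$ of $V$, and a projection of $V$ onto $V'$. Fix $k$ and $x\in E_k$. Let $O\subseteq I_k$ be a set of representatives for the orbits of the stabiliser of $x$ in $\Delta_k$, so that $|O|=\omega_k|E_k|$. Put $L=(V')^O\subseteq V^{I_k}$ and $n=d'|O|$. Then $L\cong\Z^{2n}$ acts trivially on $E_k$, and $q=\chi_{\{x\}}b_L$ is a projection over $A_k$. Let $p$ be the direct sum of
\[
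n'=\lfloor n(1-\kappa_k)\rfloor+1
\]
copies of $\chi_{\{x\}}$. We claim that $[q]-[p]\notin K_0(A)^+$.

If not, then $[q]-[p]\in K_0(A_m)^+$ for some $m>k$. Let $U=\{x\}\times Y_k\times\dots\times Y_{m-1}\subseteq E_m$. Let $W$ be the set of points of $U$ that are fixed by $F=F_k\times\dots\times F_{m-1}\subseteq\Delta_m$, so that $|W|\ge\kappa_k|U|$. Put $j=(j_k,\dots,j_{m-1})$. By \eqref{eq: embedding}, an element $a\in L$ appears in $\Lambda_m$ as $(a\otimes j,\delta)$ for some $\delta\in F$. In particular $L$ preserves $U$ and fixes $W$ pointwise.

To apply Lemma~\ref{lem: chern} we need cocycles. Any $\Delta_m$-invariant function $\vartheta:E_m\times I_m\to\Hom(V,L)$ defines a cocycle on $\Lambda_m\times E_m$ by
\[
c\big((a,\delta),y\big)=\sum_{i\in I_m}\vartheta(\delta y,i)\big(a(i)\big).
\]
Let $w\in W$, $y\in U$ and $o,o'\in O$, and suppose that an element of $\Delta_m$ carries $(w,(o,j))$ to $(y,(o',j))$. Its component in $\Delta_k$ fixes $x$, so $o'=o$. Its remaining components fix $j$ and hence lie in $F$, so $y=w$. We may therefore define $\vartheta_w$ as follows. On the orbit of $(w,(o,j))$ it is the projection $V\to V'$ followed by the inclusion of $V'$ as the $o$th coordinate of $L$, and off these orbits it is zero. The same observation shows that the associated cocycle $c_w$ satisfies \eqref{eq: independent}. Lemma~\ref{lem: chern} now gives
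\[
n'|U|\le n(|U|-|W|)\le n(1-\kappa_k)|U|,
\]
which contradicts the choice of $n'$. This proves the claim.

Let $\tau$ be a tracial state on $A$. By transitivity $\tau(\chi_{\{x\}})=1/|E_k|$. So $f\mapsto\tau(\chi_{\{x\}}f)$ is integration against a measure of this mass on $\widehat L$, and $\tau(q)=n/|E_k|$. Hence
\[
\tau(q)-\tau(p)=\frac{n-n'}{|E_k|}\ge d'\omega_k\kappa_k-\frac1{|E_k|}.
\]
The right side tends to $d'\omega$ as $k\to\infty$. Thus $\rc(A)\ge d'\omega$ for every integer $d'\le d$. For large $k$ we have $n'\le n-1$, and then \eqref{eq: stable range} gives $n[q]\ge(n-1)n[\chi_{\{x\}}]\ge n[p]$. So $n([q]-[p])$ is positive, and it is nonzero because its trace is nonzero.
\end{proof}

\begin{prop}\label{prop: upper}
If $d<\infty$, then $\rc(A)\le d\omega$.
\end{prop}

\begin{proof}
By (F5) it is enough to show that $\rc(A_k)\le d\omega_k$. Since $V^{I_k}$ acts trivially on $E_k$, we have $A_k\cong C(M)\rtimes\Delta_k$, where $M=E_k\times\widehat V^{I_k}$. The compact smooth $\Delta_k$-manifold $M$ has a finite equivariant cell structure \cite{Ill}. Attaching a cell $(\Delta_k/K)\times D^n$ changes the crossed product by a pullback along the restriction map $C(D^n,B)\to C(S^{n-1},B)$, where
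\[
B=C(\Delta_k/K)\rtimes\Delta_k\cong M_{[\Delta_k:K]}(\C)\otimes C^*(K).
\]
So $A_k$ has a recursive subhomogeneous decomposition in which this cell contributes base spaces $D^n$ with matrix sizes at least $[\Delta_k:K]$.

The interior of $\{K\}\times D^n$ embeds in the fixed set $M^K$. In particular $K$ lies in the stabiliser $H$ of some point of $E_k$. Each component of $M^K$ is a torus of dimension $2d|K\backslash I_k|$. Each $H$-orbit is a union of at most $[H:K]$ orbits of $K$, so
\[
n\le2d\,|K\backslash I_k|\le2d\,[H:K]\,|H\backslash I_k|=2d\,[H:K]\,\omega_k|E_k|=2d\omega_k[\Delta_k:K].
\]
The result follows from (F4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: rays}(1)]
Combine Lemma~\ref{lem: first action} with Propositions~\ref{prop: lower} and~\ref{prop: upper}.
\end{proof}

\subsection{A finitely generated example}\label{subsec: fg}

The construction above adds generators at every stage. We now start instead from a free product, on which the cocycles exist automatically, and impose relations that force amenability but preserve the cocycles. The notation of Section~\ref{subsec: rc} is no longer in force.

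\begin{ntn}\label{ntn: fg}
For a group $H$ and $s\ge1$, let $H^{[s]}$ be the intersection of the kernels of all actions of $H$ on sets with at most $s$ elements. Let $H^{(s)}$ be the commutator subgroup of $H^{[s]}$. The groups $H^{(s)}$ decrease with $s$, and every homomorphism $H\to H'$ maps $H^{(s)}$ into $(H')^{(s)}$. If $H$ is finitely generated, then $H^{[s]}$ has finite index, so $H/H^{(s)}$ is virtually abelian.

Let $V=\Z^2$, and write $V*\langle t\rangle=M\rtimes\langle t\rangle$, where $M$ is the free product of the groups $V_i=t^iVt^{-i}$, $i\in\Z$. For a finite interval $J\subset\Z$, let $M_J$ be generated by the $V_i$ with $i\in J$, and let $\rho_J:M\to M_J$ be the retraction that kills the other $V_i$. Put $J_k=\{0,\dots,k-1\}$.
\end{ntn}

We choose finite groups $F_1,F_2,\dots$ inductively. Put $s_k=|F_1|\cdots|F_{k-1}|$, with $s_1=1$. Let $K_k$ be the normal closure in $M$ of the groups
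\begin{equation}\label{eq: relators}
M_J^{(s_{|J|})},\qquad1\le|J|\le k.
\end{equation}
It depends only on $F_1,\dots,F_{k-1}$. The group $M_{J_k}/(M_{J_k}\cap K_k)$ is finitely generated and virtually abelian, and hence residually finite. So we can choose a surjection $\pi_k:M_{J_k}\to F_k$ onto a finite group that kills $M_{J_k}\cap K_k$, but kills no element of $M_{J_k}\setminus K_k$ of length at most $k$ in the standard generators.

The group $K=\bigcup_kK_k$ is normalised by $t$. Define
\[
\Lambda=(M/K)\rtimes\langle t\rangle.
\]
Then $\Lambda$ has three generators, and $M/K$ is locally virtually abelian. We record that
\begin{equation}\label{eq: retract}
\rho_{J_k}(K)\subseteq K_k.
\end{equation}
Indeed, if $|J|\le k$, then $\rho_{J_k}$ restricts to an endomorphism of $M_J$, and so preserves $M_J^{(s_{|J|})}$. If $|J|>k$, then it maps $M_J^{(s_{|J|})}$ into $M_{J_k}^{(s_{|J|})}\subseteq M_{J_k}^{(s_k)}$. The same argument for $k=1$ shows that $\rho_{J_1}$ kills $K$, since $V$ is abelian. Hence $V$ embeds in $\Lambda$.

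Choose distinct primes $\ell_k\ge12k\,2^k$. Let $\phi_k:M\to F_k$ be the homomorphism that is invariant under conjugation by $t^{\ell_k}$, equals $\pi_k$ on $V_i$ for $0\le i<k$, and kills $V_i$ for $k\le i<\ell_k$. Let $V*\langle t\rangle$ act on $Y_k=F_k\times\Z/\ell_k$ by
\[
t(f,j)=(f,j+1),\qquad g(f,j)=(\phi_k(t^{-j}gt^j)f,\,j)\quad(g\in M).
\]
Let $E_m$ be the orbit of $((1,0),\dots,(1,0))$ in $Y_1\times\dots\times Y_m$, and let $\Omega=\varprojlim E_m$. We call the component in $\Z/\ell_k$ of a point its \emph{$k$th residue}.

\begin{lem}\label{lem: second action}
The action on $\Omega$ factors through $\Lambda$, and is a topologically free subodometer of $\Lambda$.
\end{lem}

\begin{proof}
For the first assertion we show that $\phi_k$ kills each group $M_J^{(s_{|J|})}$. If $|J|>k$, this holds because $s_{|J|}\ge|F_k|$. If $|J|\le k$, then $J$ meets at most one of the intervals $J_k+i\ell_k$. After translating by a multiple of $\ell_k$, we may assume that $\phi_k=\pi_k\rho_{J_k}$ on $M_J$. This map kills $K$, by \eqref{eq: retract}.

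An element of $\Lambda$ outside $M/K$ changes the $k$th residue for all large $k$, and so has no fixed points. Now let $g\in M\setminus K$, and let $x\in E_m$. There is $j\in\Z$ such that $t^{-j}gt^j\in M_{J_k}$ for all large $k$. By the choice of $\pi_k$, there is $k>m$ with $\phi_k(t^{-j}gt^j)\ne1$. Then $g$ moves every point of $\Omega$ whose $k$th residue is $j$. Such a point exists over $x$, because $t^{\ell_1\cdots\ell_m}$ acts trivially on $E_m$ and transitively on $\Z/\ell_k$.
\end{proof}

Let $W_m$ be the set of points of $E_m$ whose residues $j_1,\dots,j_m$ satisfy
\begin{equation}\label{eq: far}
i-j_k\notin J_k+\ell_k\Z\qquad\text{whenever }k\le m\text{ and }|i|<k.
\end{equation}
Thus $V_i$ fixes the $k$th coordinate of each point of $W_m$ when $|i|<k$. In particular, $V$ fixes $W_m$ pointwise. Condition \eqref{eq: far} excludes fewer than $3k$ values of $j_k$. The residue map $E_m\to\prod_{k\le m}\Z/\ell_k$ is an equivariant map between transitive sets, so its fibres have equal size. Therefore
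\begin{equation}\label{eq: density}
\frac{|W_m|}{|E_m|}\ge1-\sum_{k\ge1}\frac{3k}{\ell_k}\ge\frac34.
\end{equation}

\begin{lem}\label{lem: second cocycles}
For each $w\in W_m$ there is a cocycle $c_w:\Lambda\times E_m\to V$ such that $c_w(a,y)=\delta_{y,w}\,a$ for all $a\in V$ and $y\in E_m$.
\end{lem}

\begin{proof}
Cocycles are the same as lifts of the action to homomorphisms into $V^{E_m}\rtimes\operatorname{Sym}(E_m)$. The stated formula defines a cocycle for $V$, because $V$ fixes $w$. It extends to the free product $V*\langle t\rangle$ by setting $c_w(t,\cdot)=0$. We already know that $K$ acts trivially on $E_m$. So it remains to show that $c_w(g,y)=0$ for $y\in E_m$ and $g\in M_J^{(s)}$, where $s=s_{|J|}$.

For $g\in V_i$, the function $c_w(g,\cdot)$ is supported at $t^iw$. So if the orbit $M_Jy$ contains no point $t^iw$ with $i\in J$, then $c_w(\cdot,y)$ vanishes on all of $M_J$. Otherwise $M_Jy=t^iM_{J-i}w$ for some $i\in J$. Every element of $J-i$ has absolute value less than $|J|$. So by \eqref{eq: far}, the group $M_{J-i}$ fixes the $k$th coordinate of $w$ for all $k\ge|J|$. It also preserves all residues. Hence
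\[
|M_Jy|\le|F_1|\cdots|F_{|J|-1}|=s,
\]
and $M_J^{[s]}$ fixes $y$. The restriction of $c_w(\cdot,y)$ to $M_J^{[s]}$ is then a homomorphism into the abelian group $V$, and so it kills $M_J^{(s)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: rays}(2)]
In view of Lemma~\ref{lem: second action}, we need only exhibit perforation in $K_0$ of
\[
A=C(\Omega)\rtimes\Lambda=\varinjlim C(E_m)\rtimes\Lambda.
\]
Let $N=|E_1|\ge\ell_1\ge24$. Choose $x\in E_1$, and put $p=1-\chi_{\{x\}}$. Since $[1]=N[\chi_{\{x\}}]$, inequality \eqref{eq: stable range} gives $N[b_V]\ge(N-1)[1]=N[p]$. The class $[b_V]-[p]$ has trace $1/N$, so $N([b_V]-[p])$ is positive and nonzero.

If $[b_V]-[p]$ were positive, it would be positive in $K_0(C(E_m)\rtimes\Lambda)$ for some $m$. Apply Lemma~\ref{lem: chern} with $L=V$, $U=E_m$, $W=W_m$ and the cocycles of Lemma~\ref{lem: second cocycles}. By \eqref{eq: density} we would have
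\[
(1-1/N)\,|E_m|\le|E_m|-|W_m|\le\tfrac14|E_m|,
\]
which is false.
\end{proof}

\begin{rmk}
Both constructions rely on a nontrivial subgroup whose fixed set is nowhere dense but has positive measure. Some failure of essential freeness is unavoidable. A subodometer has dynamical comparison, so if the group is amenable and the action is essentially free, then the action is almost finite and the crossed product is $\ZZ$-stable \cite{GGGKN}. Joseph's examples show that the failure of essential freeness does not by itself prevent $\ZZ$-stability. The additional ingredient here is the independence condition \eqref{eq: independent}.
\end{rmk}

\end{document}
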